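\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Ap}{\mathcal{A}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{statement}[theorem]{Statement}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
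\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{The Bruhat--Tits fixed point theorem\\ for non-smooth group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\OO$ be a henselian discrete valuation ring with residue characteristic $p$, and let $G$ be a tamely ramified reductive group over its fraction field. We prove that, when $p$ is not a torsion prime for $G$, the Bruhat--Tits fixed point theorem holds for every flat affine $\OO$-group scheme $H$: any homomorphism from the generic fibre of $H$ to $G$ extends to a homomorphism from $H$ to a Bruhat--Tits group scheme. For split $G$ the condition on $p$ is necessary, over every such ring, and we identify the obstruction. Away from torsion primes it follows that the maximal flat models of $G$ are smooth and are those of Bruhat and Tits, and that the maximal orders in the Lie algebra of an adjoint group are parahoric. Morozov's Theorem in characteristic $p$ is recovered by taking $\OO=k[[t]]$.
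\end{abstract}

\section{Introduction}

Let $\OO$ be a henselian discrete valuation ring and let $G$ be a reductive group over its fraction field $K$. Reductive groups are connected. We write:
\begin{itemize}
\item $\varpi$ for a uniformiser of $\OO$ and $v$ for the valuation with $v(\varpi)=1$,
\item $k$ for the residue field, which need not be perfect, and $p\geq 0$ for its characteristic,
\item $\OO^{\sh}$ for the strict henselisation of $\OO$ and $K^{\sh}$ for its fraction field.
\end{itemize}
Unless otherwise stated $G$ is \emph{tamely ramified}, that is, it splits over a tamely ramified extension of $K$. A \emph{model} of $G$ is a flat affine $\OO$-group scheme of finite type with generic fibre $G$, and a morphism of models is one that induces the identity of $G$. Each point $x$ of the extended building $\BB(G,K)$ defines a \emph{Bruhat--Tits model} $\GG_x$. It is the smooth model for which $\GG_x(\OO^{\sh})$ is the full stabiliser of $x$ in $G(K^{\sh})$.

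Morozov's Theorem and the Borel--Tits Theorem \cite{BoT} place the normaliser of a nil subalgebra, respectively of a unipotent subgroup, inside a parabolic subgroup. They are fixed point theorems for the spherical building. In characteristic $p>0$ the first does not follow from the second, because normalisers need not be smooth; M.~Jeannin identifies this as the obstruction in \cite{Je}. The affine building raises the same difficulty. By the Bruhat--Tits fixed point theorem, every \emph{smooth} model of $G$ maps to some $\GG_x$. But the group schemes that arise in practice, such as the stabiliser of a lattice or a finite flat group scheme, are usually only flat. A flat group scheme is not determined by its points, even over ramified extensions of $\OO$, and so the action of these points on the building does not control it. This article determines when the following statement holds.

\begin{statement}[Fixed point theorem for flat group schemes]\label{statement}
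For every flat affine $\OO$-group scheme $H$ and every homomorphism $\rho:H_K\to G$, there is a point $x\in\BB(G,K)$ such that $\rho$ extends to a homomorphism $H\to\GG_x$.
\end{statement}

For $\GL_n$ this is the existence of a stable lattice \cite{Se}. For $p=0$ it reduces to the smooth case by Cartier's theorem, which is how it enters the semistable reduction theorem of V.~Balaji and C.~S.~Seshadri \cite{BS}. In general the answer is governed by the torsion primes of $G$, whose list is given in Section~\ref{context}.

\begin{theorem}\label{main}
Let $G$ be a tamely ramified reductive $K$-group.
\begin{enumerate}
\item If $p$ is not a torsion prime for $G$, then Statement~\ref{statement} holds.
\item If $G$ is split and $p$ is a torsion prime for $G$, then Statement~\ref{statement} fails, with $H=\mu_p^r$ for some $r$.
\end{enumerate}
\end{theorem}

For instance, the statement holds for every split simply connected group as soon as $p\geq7$. No condition is placed on the absolute ramification of $K$.

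Both parts are explained by a criterion that is valid for every $p$. Call an $\OO$-algebra \emph{admissible} if it is a strictly henselian discrete valuation ring with uniformiser $\varpi$.

\begin{theorem}\label{obstruction}
Assume that $G$ is split. Let $H$ be a flat affine $\OO$-group scheme of finite type and let $\rho:H_K\to G$ be a homomorphism. The following are equivalent:
\begin{enumerate}
\item $\rho$ extends to $H\to\GG_x$ for some $x\in\BB(G,K)$;
\item for every admissible $\OO'$ and every fppf $H$-torsor over $\OO'$, the $G$-torsor over $\OO'[1/\varpi]$ induced by $\rho$ is trivial.
\end{enumerate}
\end{theorem}

The idea of the proof is to realise $H$ as an isotropy group of a smooth groupoid. We apply the circumcentre construction of Bruhat and Tits to the groupoid and only then restrict to $H$. This forces us to work over valuation rings with imperfect residue field, where a $G$-torsor may be wildly ramified. That is where torsion primes appear.

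The first consequence describes all the models of $G$. A model is \emph{maximal} if every morphism of models with that source is an isomorphism.

\begin{corollary}\label{cor_models}
Assume that $p$ is not a torsion prime for $G$.
\begin{enumerate}
\item Every model of $G$ is obtained from a Bruhat--Tits model by finitely many dilatations along subgroup schemes of the special fibres. In particular every maximal model is a Bruhat--Tits model, hence is smooth.
\item If $G$ is split, semisimple and simply connected, the maximal models are exactly the parahoric group schemes attached to the vertices of $\BB(G,K)$.
\end{enumerate}
If instead $G$ is split and $p$ is a torsion prime, some model of $G$ maps to no smooth model.
\end{corollary}

The second is an arithmetic form of Morozov's Theorem. An \emph{order} of $\mathfrak{g}=\Lie(G)$ is an $\OO$-lattice of full rank that is stable under the bracket.

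\begin{corollary}\label{cor_orders}
Assume that $G$ is adjoint and that $p$ is not a torsion prime for $G$. Then every order of $\mathfrak{g}$ is contained in $\Lie(\GG_x)$ for some $x\in\BB(G,K)$. When $G$ is split, the maximal orders are exactly the $\Lie(\GG_x)$ with $x$ a vertex.
\end{corollary}

Taking $\OO=k[[t]]$ gives results over a field. Below, $\rad_p$ denotes the largest $p$-nil ideal of a restricted Lie algebra, and normalisers are scheme-theoretic.

\begin{corollary}\label{cor_field}
Let $G$ be a reductive group over an algebraically closed field $k$ whose characteristic $p>0$ is not a torsion prime for $G$.
\begin{enumerate}
\item Let $\mathfrak{u}\subseteq\mathfrak{g}$ be a subalgebra made of nilpotent elements. There is a parabolic subgroup $P$ with $N_G(\mathfrak{u})\subseteq P$ and $\mathfrak{u}\subseteq\Lie(\Rad_U(P))$. If $\mathfrak{u}=\rad_p(N_{\mathfrak{g}}(\mathfrak{u}))$, both inclusions are equalities.
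\item Every homomorphism from an affine $k$-group scheme to the loop group $R\mapsto G(R((t)))$ factors through $R\mapsto\GG_x(R[[t]])$ for some $x\in\BB(G,k((t)))$.
\item For a finite $k$-group scheme $F$, the group $G$ has finitely many closed orbits on $\Hom(F,G)$. In particular, up to conjugacy, only finitely many homomorphisms $F\to G$ factor through no proper parabolic subgroup.
\end{enumerate}
\end{corollary}

The closest earlier results that we know of are the following.
\begin{itemize}
\item Smooth models are the subject of \cite{BT2}. For non-smooth ones, W.~Waterhouse and B.~Weisfeiler \cite{WW} show that a morphism of models is a composite of dilatations, and study the one-dimensional case. G.~Prasad and J.-K.~Yu \cite{PY} determine the models whose reduced geometric special fibre has reductive identity component.
\item Morozov's Theorem in characteristic $p$ is proved by V.~Balaji, P.~Deligne and A.~J.~Parameswaran \cite{BDP} under a low height assumption, and case by case by A.~Premet and D.~I.~Stewart \cite[Corollary 1.4]{PS} under the standard hypotheses. Jeannin \cite{Je} gives a uniform proof for $p$ larger than the Coxeter number, and for separably good $p$ when the normaliser is assumed infinitesimally saturated. Separably good primes are not torsion primes, so Corollary~\ref{cor_field} shows that this assumption is automatic.
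\item The use of the torsion index to control torsors is due to A.~Grothendieck \cite{Gr}; its relevance to nil subalgebras is discussed in \cite{LMT}. The idea of deducing a statement of Borel--Tits type from buildings and Galois cohomology over $k((t))$ comes from P.~Gille \cite{Gi1}.
\item For finite groups, the last part of Corollary~\ref{cor_field} is a theorem of B.~Martin \cite{Ma}. S.~Cotner \cite{Co} derives finiteness results of this kind from the classical fixed point theorem, and our deduction follows the same valuative principle.
\end{itemize}
At torsion primes we obtain a criterion and counterexamples, but no classification of the maximal models.

Section~\ref{prerequisites} collects the tools, and Section~\ref{first} reduces the problem to a split group over a strictly henselian ring. Theorem~\ref{obstruction} is proved in Section~\ref{section_obstruction}, and the two parts of Theorem~\ref{main} in Sections~\ref{section_nontorsion} and~\ref{section_torsion}. The corollaries are proved in Section~\ref{applications}.

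\section{Prerequisites}\label{prerequisites}

\subsection{Context}\label{context}

Let $\Phi$ be the root system of $G$ over an algebraic closure and let $X_*$ be the cocharacter lattice of a maximal torus. A prime $p$ is a \emph{torsion prime} for $G$ if $X_*/\ZZ\Phi^{\vee}$ has $p$-torsion, or if $p$ appears in the following table for some component of $\Phi$ (see \cite{De,St}). By convention $0$ is not a torsion prime.
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
Type & $A_n$, $C_n$ & $B_n$ ($n\geq3$), $D_n$ ($n\geq4$), $G_2$ & $F_4$, $E_6$, $E_7$ & $E_8$\\ \hline
Primes & none & $2$ & $2,3$ & $2,3,5$\\ \hline
\end{tabular}
\end{center}

Let $\mathcal{X}$ be an affine $\OO$-scheme and let $Z\subseteq\mathcal{X}_K$ be a closed subscheme. Its schematic closure $\mathcal{Z}$ is flat over $\OO$, and
\begin{equation}\label{closure}
\mathcal{Z}(R)=\mathcal{X}(R)\cap Z(R[1/\varpi])\quad\text{for every flat $\OO$-algebra $R$.}
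\end{equation}
If $G\subseteq\GL(V)$ and $\Lambda\subset V$ is a lattice, the closure of $G$ in $\GL(\Lambda)$ is a model of $G$. We denote it by $\GG^{\Lambda}$.

\begin{lemma}\label{stable}
Let $H$ be a flat affine $\OO$-group scheme and let $\rho:H_K\to G\subseteq\GL(V)$ be a homomorphism. Then $\rho$ extends to $H\to\GG^{\Lambda}$ for some lattice $\Lambda\subset V$.
\end{lemma}

\begin{proof}
By \cite[1.5]{Se}, a basis of the $\OO[H]$-comodule $V$ lies in a subcomodule $\Lambda$ of finite type over $\OO$. The resulting homomorphism $H\to\GL(\Lambda)$ factors through $\GG^{\Lambda}$ by \eqref{closure}.
\end{proof}

As $H$ is flat, a morphism of schemes from $H$ to a model of $G$ that extends $\rho$ is unique and is automatically a homomorphism.

\subsection{The building of a split group}\label{building}

In this subsection and the next, $G$ is split. We also write $G$ for the split reductive $\OO$-group scheme with this generic fibre. Fix a split maximal $\OO$-torus $T$. Let $\Ap=X_*(T)\otimes\RR$ be its apartment, with a Euclidean metric invariant under the Weyl group, and let $o\in\Ap$ be the origin, whose stabiliser is $G(\OO)$.

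The building $\BB(G,K)$ is a complete CAT(0) space. For every $a\in\Ap$ one has, by \cite[7.4]{BT1},
\begin{equation}\label{bruhat}
\BB(G,K)=\Stab(a)\cdot\Ap,\qquad G(K)=\bigcup_{\mu\in X_*(T)}\Stab(a)\,\mu(\varpi)\,G(\OO).
\end{equation}
A non-empty bounded subset $S$ of the building lies in a unique closed ball of minimal radius. The centre of this ball is the \emph{circumcentre} of $S$. It belongs to every closed convex set containing $S$ (see \cite[II.2.4 and II.2.7]{BH}).

Choose a closed immersion $G\subseteq\GL_n$ over $\OO$ such that $T$ acts on the standard basis $e_1,\dots,e_n$ through characters $\chi_1,\dots,\chi_n$. For $a\in\Ap$ and $r\in\RR$ define a lattice of $V=K^n$ by
\[V_{a,r}=\bigoplus_i\varpi^{\lceil r-\chi_i(a)\rceil}\OO e_i.\]
An element $m\in N_G(T)(K)$ sends $V_{a,r}$ to $V_{ma,r}$. A root element $u_\alpha(y)$ with $v(y)+\alpha(a)\geq0$ preserves $V_{a,r}$. By the construction of the building, $V_{x,r}:=gV_{a,r}$ therefore depends only on $r$ and on $x=ga$. The family $(V_{x,r})_r$ determines $x$, since any two points lie in one apartment and the $\chi_i$ generate $X^*(T)$. So $\Stab(x)$ is the stabiliser of this family of lattices.

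Let $\OO'$ be a henselian discrete valuation ring over $\OO$ with uniformiser $\varpi$ and fraction field $K'$. Then $\BB(G,K)$ embeds isometrically in $\BB(G,K')$ as a closed convex subset. The two buildings share the apartment $\Ap$, and the lattices attached to $x\in\BB(G,K)$ over $K'$ are the $V_{x,r}\otimes\OO'$.

\subsection{Bruhat--Tits models}

For $a\in\Ap$, the endomorphisms of $V$ that preserve all the $V_{a,r}$ form the $\OO$-algebra
\[M_a=\{(f_{ij})\in M_n(K)\mid v(f_{ij})\geq\chi_j(a)-\chi_i(a)\text{ for all }i,j\}.\]
We write $M_a^{\times}$ for its group scheme of units. The description of $\GG_a$ as a fixed point scheme used below is well known. We include the argument because the denominator of $a$ may be divisible by $p$.

\begin{lemma}\label{closed}
The model $\GG_a$ is the schematic closure of $G$ in $M_a^{\times}$. For $\OO'$ as above, $\GG_a(\OO')$ is the stabiliser of $a$ in $G(K')$.
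\end{lemma}

\begin{proof}
By \eqref{closure}, the $\OO'$-points of the closure form the stabiliser of $a$ in $G(K')$. A smooth model is determined by its $\OO^{\sh}$-points \cite[1.7]{BT2}, so it suffices to show that the closure is smooth.

The algebra $M_a$ depends only on the integers $\lceil\chi_j(a)-\chi_i(a)\rceil$. Prescribing them amounts to a system of rational linear inequalities. We may thus assume that $a=\lambda/m$ with $\lambda\in X_*(T)$ and $m\geq1$. Put $\lambda_i=\langle\chi_i,\lambda\rangle$ and $\OO_m=\OO[s]/(s^m-\varpi)$. Let $\mu_m$ act on $\Res_{\OO_m/\OO}\GL_n$ by
\[\zeta*g(s)=\lambda(\zeta)^{-1}g(\zeta s)\lambda(\zeta).\]
A matrix is fixed exactly when its $(i,j)$ entry is homogeneous of degree $\lambda_i-\lambda_j$ modulo $m$ in $s$. Hence $f\mapsto\lambda(s)f\lambda(s)^{-1}$ identifies $M_a^{\times}$ with $(\Res_{\OO_m/\OO}\GL_n)^{\mu_m}$. Under this identification, the closed subgroup scheme $(\Res_{\OO_m/\OO}G)^{\mu_m}$ has generic fibre $G$. It is smooth because $\mu_m$ is linearly reductive \cite[A.8.10]{CGP}. In particular it is flat, so it is the closure of $G$.
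\end{proof}

\subsection{Tamely ramified groups}\label{tame}

Let $E/K$ be a finite tamely ramified Galois extension that splits $G$, and put $\widetilde{E}=EK^{\sh}$. The group $\Gal(\widetilde{E}/K)$ acts on $\BB(G,\widetilde{E})$ with finite orbits, and we choose the metric to be invariant. Unramified and tame descent (see \cite[\S5]{BT2} and \cite{Pr}) give
\[\BB(G,K)=\BB(G,E)^{\Gal(E/K)}=\BB(G,\widetilde{E})^{\Gal(\widetilde{E}/K)}.\]
For $x\in\BB(G,K)$, let $\GG_{x,E}$ be the corresponding model of $G_E$. Then
\begin{equation}\label{descent_model}
\GG_x=(\Res_{\OO_E/\OO}\GG_{x,E})^{\Gal(E/K)}.
\end{equation}
Indeed, the right-hand side has the required generic fibre and $\OO^{\sh}$-points. It is smooth since the inertia group has order invertible in $\OO$ (see \cite[Proposition 3.4]{Ed}).

\section{First steps}\label{first}

Let $H$ be a flat affine $\OO$-group scheme and let $\rho:H_K\to G$ be a homomorphism. Its \emph{fixed locus} is
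\[\BB(G,K)^{\rho}=\{x\in\BB(G,K)\mid\rho\text{ extends to }H\to\GG_x\}.\]

\subsection{Convexity and descent}

\begin{lemma}\label{convex}
Assume that $G$ is split. The set $\BB(G,K)^{\rho}$ is closed and convex, and it meets each apartment in a rational polyhedron.
\end{lemma}

\begin{proof}
Let $g\in G(K)$ and let $c_{ij}\in\OO[H][1/\varpi]$ be the matrix coefficients of $g^{-1}\rho g$. By Lemma~\ref{closed} and \eqref{closure}, a point $ga$ with $a\in\Ap$ is in the fixed locus if and only if
\begin{equation}\label{inequalities}
c_{ij}\in\varpi^{\lceil\chi_j(a)-\chi_i(a)\rceil}\OO[H]\quad\text{for all }i,j.
\end{equation}
(The same condition for the inverse matrix follows by applying the antipode.) These are inequalities $\chi_j(a)-\chi_i(a)\leq n_{ij}$ with $n_{ij}\in\ZZ\cup\{+\infty\}$. This gives the last assertion, and hence convexity.

Suppose that points $x_l$ of the fixed locus converge to $x$. By \eqref{bruhat} we can write $x=g_la$ and $x_l=g_la_l$, where $a\in\Ap$ does not depend on $l$ and $a_l\to a$. For large $l$ we have
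\[\lceil\chi_j(a_l)-\chi_i(a_l)\rceil\geq\lceil\chi_j(a)-\chi_i(a)\rceil\quad\text{for all }i,j.\]
So \eqref{inequalities} for $x_l$ implies \eqref{inequalities} for $x$.
\end{proof}

\begin{proposition}\label{reduction}
With the notation of Section~\ref{tame}, if $\BB(G,\widetilde{E})^{\rho}$ is non-empty then so is $\BB(G,K)^{\rho}$.
\end{proposition}

\begin{proof}
The set $\BB(G,\widetilde{E})^{\rho}$ is closed and convex by Lemma~\ref{convex}. It is Galois stable because $H$ and $\rho$ are defined over $\OO$ and $K$. It therefore contains the circumcentre $x$ of any of its Galois orbits, and $x\in\BB(G,K)$. By faithful flatness, $\rho_E$ extends to $H_{\OO_E}\to\GG_{x,E}$. The corresponding homomorphism $H\to\Res_{\OO_E/\OO}\GG_{x,E}$ factors through $\GG_x$ by \eqref{closure} and \eqref{descent_model}.
\end{proof}

\subsection{When the group scheme is smooth}\label{smooth}

If $H$ is smooth, the fixed locus is non-empty whatever $p$ is. Indeed the bounded group $\rho(H(\OO_{\widetilde{E}}))$ fixes a point $x$ of $\BB(G,\widetilde{E})$. The integral points of $H$ are dense in its reduced special fibre, so $\rho$ extends to the model attached to $x$ by \cite[1.7.6]{BT2}. Proposition~\ref{reduction} then applies.

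Without smoothness this argument fails. Over $\ZZ_p[\zeta_p]$, for example, the group schemes $\mu_p$ and $\ZZ/p$ have the same points in every valuation ring that is flat over the base. Yet no isomorphism between their generic fibres extends to a morphism $\mu_p\to\ZZ/p$.

\section{Circumcentres and the obstruction}\label{section_obstruction}

In this section $G$ is split and $p$ is arbitrary. The fraction fields of the admissible rings $\OO',\OO'',\OO_1,\OO_2$ are denoted by $K',K'',K_1,K_2$.

\subsection{Circumcentres and smooth base change}

\begin{lemma}\label{specialisation}
Let $\OO'\subseteq\OO''$ be admissible rings such that $\OO''$ is a filtered colimit of smooth $\OO'$-algebras. Let $Z$ be an affine $\OO'$-scheme of finite type with $Z(\OO')\neq\emptyset$, and let $\varphi:Z_{K'}\to G_{K'}$ be a morphism of schemes. Then
\[S'=\varphi(Z(\OO'))\cdot o\subseteq\BB(G,K')\quad\text{and}\quad S''=\varphi(Z(\OO''))\cdot o\subseteq\BB(G,K'')\]
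are bounded and have the same circumcentre.
\end{lemma}

\begin{proof}
There is an integer $M$ such that the entries of $\varphi(w)^{\pm1}$ have valuation at least $-M$ for all $w\in Z(\OO'')$. If $\varphi(w)\in G(\OO'')\mu(\varpi)G(\OO'')$, then $|\langle\chi_i,\mu\rangle|\leq M$ for all $i$. So both sets are bounded.

Let $z\in\BB(G,K')$ be the circumcentre of $S'$. It is also its circumcentre in $\BB(G,K'')$, because the smaller building is closed and convex in the larger one. Since $S'\subseteq S''$, it is enough to show that every distance from $z$ to a point of $S''$ is also the distance from $z$ to a point of $S'$. Multiplying $\varphi$ on the left by an element of $G(K')$, we may assume that $z\in\Ap$.

Let $w\in Z(\OO'')$. By \eqref{bruhat} and Lemma~\ref{closed},
\[\varphi(w)=b\,\mu(\varpi)\,b'\quad\text{with }b\in\GG_z(\OO''),\ \mu\in X_*(T),\ b'\in G(\OO'').\]
The points $w,b,b'$ come from a smooth $\OO'$-algebra $A$ mapping to $\OO''$, and we can choose $A$ so that this equality holds in $G(A[1/\varpi])$. The ring $A/\varpi A$ is non-zero since $\varpi$ is not invertible in $\OO''$. As $\OO'$ is strictly henselian, there is an $\OO'$-algebra homomorphism $A\to\OO'$. It sends $w$ to a point $w_0\in Z(\OO')$ with $\varphi(w_0)\in\GG_z(\OO')\,\mu(\varpi)\,G(\OO')$. Hence
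\[d(z,\varphi(w)o)=d(z,\mu(\varpi)o)=d(z,\varphi(w_0)o).\qedhere\]
\end{proof}

\subsection{Proof of Theorem~\ref{obstruction}}

If $\rho$ extends to $H\to\GG_x$, an $H$-torsor over an admissible ring $\OO'$ induces a $\GG_x$-torsor. The latter is smooth over a strictly henselian ring, hence trivial. So the first condition implies the second.

Assume the second condition. By Proposition~\ref{reduction} we may suppose that $\OO$ is strictly henselian.

\medskip\noindent\emph{Step 1: a smooth groupoid.}
Embed $H$ as a closed subgroup scheme of $\Gamma=\GL_{N,\OO}$ (see \cite[1.4.5]{BT2}). By \cite[Th\'eor\`eme 4.C]{An} the fppf quotient $Y=\Gamma/H$ is a scheme, and it is separated and of finite type over $\OO$. The morphism $\Gamma\to Y$ is faithfully flat and $\Gamma$ is smooth over $\OO$. Therefore $Y$ is smooth over $\OO$.

Consider the $G$-torsor $\mathcal{E}=\Gamma_K\times^{H_K}G$ over $Y_K$, with its left action of $\Gamma_K$. Let $\OO_1$ be the strict henselisation of $Y$ at the generic point of $Y_k$. This ring is admissible, so by hypothesis $\mathcal{E}$ has a section over $K_1$. By spreading out, we obtain:
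\begin{itemize}
\item an \'etale morphism $f:U\to Y$ with $U$ affine,
\item a point $u_1\in U(\OO_1)$ above the canonical point of $Y(\OO_1)$,
\item a section $\sigma$ of $\mathcal{E}$ over $U_K$.
\end{itemize}
Define
\[R=\{(u,\gamma,u')\in U\times\Gamma\times U\mid f(u)=\gamma f(u')\}.\]
This scheme is affine, as $Y$ is separated. Its projections to $U\times\Gamma$ and to $\Gamma\times U$ are base changes of $f$, so both projections $R\to U$ are smooth. It is a groupoid over $U$, with composition $(u,\gamma,u')(u',\gamma',u'')=(u,\gamma\gamma',u'')$. The formula
\[\gamma\cdot\sigma(u')=\sigma(u)\cdot c(u,\gamma,u')\]
defines a morphism $c:R_K\to G$ such that $c(rr')=c(r)c(r')$.

\medskip\noindent\emph{Step 2: an equivariant family of points.}
For an admissible $\OO'$ and $u\in U(\OO')$, put
\[S(u)=\{c(u,\gamma,u')\cdot o\mid(u,\gamma,u')\in R(\OO')\}\subseteq\BB(G,K').\]
This is a set of the kind considered in Lemma~\ref{specialisation}, with $Z$ the fibre of the first projection $R\to U$ at $u$. This fibre contains $(u,1,u)$. Let $z(u)$ be the circumcentre of $S(u)$.

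If $r=(u,\gamma,u')\in R(\OO')$, composition with $r$ is a bijection from the fibre at $u'$ to the fibre at $u$. Thus $S(u)=c(r)S(u')$, and so
\begin{equation}\label{equivariance}
z(u)=c(r)\,z(u').
\end{equation}
By Lemma~\ref{specialisation}, $z(u)$ does not change when $\OO'$ is replaced by an admissible ring that is a filtered colimit of smooth $\OO'$-algebras.

\medskip\noindent\emph{Step 3: making the cocycle integral.}
Write $z(u_1)=gx$ with $g\in G(K_1)$ and $x\in\Ap\subseteq\BB(G,K)$. There are an affine \'etale $U$-scheme $U'$ and a lift of $u_1$ to $U'(\OO_1)$ such that $g$ comes from a morphism $g:U'_K\to G$. After shrinking $U'$, we may assume that $U'_k$ is irreducible. Then $\OO_1$ is the strict henselisation of $U'$ at the generic point of $U'_k$.

Put $R'=U'\times_UR\times_UU'$. It is affine, and its two projections to $U'$ are smooth. The section $\sigma'=\sigma\cdot g$ over $U'_K$ has the cocycle
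\[c'(u,\gamma,u')=g(u)^{-1}\,c(u,\gamma,u')\,g(u'),\]
where we omit the map $U'\to U$ from the notation. We claim that $c'$ extends to a morphism $R'\to\GG_x$.

Let $\xi$ be a generic point of $R'_k$. The strict henselisation $\OO_2$ of $R'$ at $\xi$ is admissible. Let $r=(u,\gamma,u')\in R'(\OO_2)$ be the canonical point. The first projection is flat, so it sends $\xi$ to the generic point of $U'_k$. Hence $u$ is the image of $u_1$ under some local homomorphism $\OO_1\to\OO_2$.

For this homomorphism, $\OO_2$ is ind-\'etale over the smooth $\OO_1$-algebra $\OO[R']\otimes_{\OO[U']}\OO_1$, because both rings are ind-\'etale over $\OO[R']$. So $\OO_2$ is a filtered colimit of smooth $\OO_1$-algebras, and Step~2 gives $z(u)=g(u)x$. The same argument with the other projection gives $z(u')=g(u')x$. By \eqref{equivariance}, the element $c'(r)$ fixes $x$. Thus $c'(r)\in\GG_x(\OO_2)$ by Lemma~\ref{closed}.

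Consequently, for $\psi\in\OO[\GG_x]$, the function $\psi\circ c'$ on $R'_K$ has no pole along any component of $R'_k$. Since $R'$ is smooth over $\OO$, this function lies in $\OO[R']$. The claim follows.

\medskip\noindent\emph{Step 4: restriction to $H$.}
The scheme $\Gamma\times_YU'$ is \'etale over $\Gamma$, hence smooth over $\OO$. Its special fibre is non-empty because $\Gamma\to Y$ is surjective. It therefore has an $\OO$-point $(\gamma_0,u_0)$. We obtain a morphism
\[j:H\to R',\qquad h\mapsto(u_0,\gamma_0h\gamma_0^{-1},u_0).\]
The fibre of $\mathcal{E}$ at $u_0$ contains the $K$-point $e=[\gamma_0,1]$, and $\gamma_0h\gamma_0^{-1}\cdot e=e\cdot\rho(h)$. Write $\sigma'(u_0)=e\cdot g_0$ with $g_0\in G(K)$. Then $c'\circ j_K=g_0^{-1}\rho\,g_0$. By Step~3 this morphism extends to $H\to\GG_x$. So $\rho$ extends to $H\to\GG_{g_0x}$. \qed

\section{The fixed point theorem away from torsion primes}\label{section_nontorsion}

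\subsection{Torsors over a strictly henselian field}

We use two published results. Let $G$ be split, with Borel subgroup $B$.
\begin{itemize}
\item (Grothendieck \cite{Gr}, Demazure \cite{De}.) There is a positive integer $t(G)$, whose prime divisors are the torsion primes of $G$, such that $\mathcal{E}/B$ has a zero-cycle of degree $t(G)$ for every $G$-torsor $\mathcal{E}$ over any field.
\item (Gille \cite{Gi3}, see also Prasad \cite{Pr}.) Over a henselian discretely valued field with separably closed residue field, a semisimple group that becomes quasi-split over a finite tamely ramified extension is quasi-split.
\end{itemize}

\begin{lemma}\label{vanishing}
Assume that $G$ is split and that $p$ is not a torsion prime for $G$. If $\OO'$ is admissible, every $G$-torsor over $K'$ is trivial.
\end{lemma}

\begin{proof}
Torsors under $B$ over a field are trivial. So a $G$-torsor $\mathcal{E}$ is trivial over a field $L$ exactly when $\mathcal{E}/B$ has an $L$-point. By the first result, $\mathcal{E}$ becomes trivial over a finite extension $L/K'$ whose degree is invertible in $\OO'$. Such an extension is separable. It is also tamely ramified, because wild inertia is a normal pro-$p$ subgroup and so lies in every open subgroup of index prime to $p$.

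The inner twist of $G$ by $\mathcal{E}$ splits over $L$. By the second result, applied to its derived group, it has a Borel subgroup over $K'$. Its variety of Borel subgroups is $\mathcal{E}/B$, so $\mathcal{E}$ is trivial.
\end{proof}

\subsection{Proof of the first part of Theorem~\ref{main}}

By Proposition~\ref{reduction} we may assume that $G$ is split. By Lemma~\ref{stable}, $\rho$ extends to $H\to\GG^{\Lambda}$ for some lattice $\Lambda$. The group scheme $\GG^{\Lambda}$ is of finite type, and by Lemma~\ref{vanishing} it satisfies the second condition of Theorem~\ref{obstruction}. We get a morphism of models $\GG^{\Lambda}\to\GG_x$, and the composite $H\to\GG_x$ extends $\rho$. \qed

\begin{corollary}[Potential good reduction]\label{good_reduction}
Assume that $G$ is split and that $p$ is not a torsion prime for $G$. Let $H$ be a flat affine $\OO$-group scheme and let $\rho:H_K\to G$ be a homomorphism. There is a finite extension $L/K$ such that a $G(L)$-conjugate of $\rho_L$ extends to $H_{\OO_L}\to G_{\OO_L}$.
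\end{corollary}

\begin{proof}
By Theorem~\ref{main} and Lemma~\ref{convex}, the fixed locus contains a point $g\cdot(\lambda/m)$ with $\lambda\in X_*(T)$. Let $L=K(s)$ with $s^m=\varpi$. By \eqref{inequalities}, the conjugate of $\rho$ by $\lambda(s)g^{-1}$ has its matrix coefficients in $\OO_L[H]$.
\end{proof}

\begin{remark}\label{weil}
Statement~\ref{statement} passes to products, and by adjunction to Weil restrictions along finite separable extensions, wild or not. This is because buildings and Bruhat--Tits models are compatible with these operations.

An adjoint group is a product of Weil restrictions of absolutely simple adjoint groups. If $p\geq5$, each of the latter becomes an inner form over a tame extension. If moreover $p$ is not a torsion prime, it then splits over a further unramified extension, by Lemma~\ref{vanishing}. So Statement~\ref{statement} and Corollary~\ref{cor_orders} hold for \emph{all} adjoint groups when $p\geq5$ is not a torsion prime.
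\end{remark}

\section{Torsion primes}\label{section_torsion}

In this section $p>0$.

\begin{lemma}\label{toral}
Assume that $\OO$ is strictly henselian and let $\GG$ be a smooth affine $\OO$-group scheme. Every homomorphism $\mu_p^r\to\GG$ factors through a homomorphism $\mathbb{G}_m^d\to\GG$.
\end{lemma}

\begin{proof}
Let $A'$ be the image of $\mu_p^r$ in $\GG_k$. Its centraliser $Z$ is smooth \cite[A.8.10]{CGP}. Let $S$ be a maximal torus of $Z$; it is split because $k$ is separably closed. As $A'$ is connected, it is a central subgroup of $Z^0$, so it lies in the Cartan subgroup $Z_{Z^0}(S)$. The quotient of this Cartan subgroup by $S$ is unipotent. Hence $A'\subseteq S$.

The scheme of homomorphisms from a group of multiplicative type to $\GG$ is smooth, and so is the transporter between two such homomorphisms \cite[XI, 4.2 and 5.2]{SGA3}. By Hensel's lemma, the inclusion of $S$ lifts to $\mathbb{G}_m^d\to\GG$. The homomorphism $\mu_p^r\to S$ lifts to $\OO$ as well, since both groups are diagonalisable. The composite of these lifts agrees with the given homomorphism modulo $\varpi$, so the two are conjugate under $\GG(\OO)$.
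\end{proof}

\begin{lemma}\label{character}
There is a continuous homomorphism $\Gal(K^s/K)\to\ZZ_p$ whose restriction to $\Gal(K^s/K^{\sh})$ is surjective.
\end{lemma}

\begin{proof}
Let $\Pi_K$ and $\Pi_k$ be the maximal abelian pro-$p$ quotients of the absolute Galois groups of $K$ and $k$. A field of characteristic $p$ has $p$-cohomological dimension at most one, so $\Pi_k$ is a free abelian pro-$p$ group. Hence $\Pi_K\cong I\times\Pi_k$, where $I$ is the image of inertia.

The field $K$ has a ramified $\ZZ_p$-extension. In characteristic $0$, take the cyclotomic one. In characteristic $p$, the group $\Pi_K$ is also free, and we take any $\ZZ_p$-extension containing a root of $X^p-X-\varpi^{-1}$. So $I$ has a quotient isomorphic to $\ZZ_p$, and the lemma follows.
\end{proof}

\subsection{Proof of the second part of Theorem~\ref{main}}

Let $W$ be the Weyl group of $T$. A subspace of $X_*(T)/p$ defines a subgroup scheme $A\cong\mu_p^r$ of $T$ over $\ZZ$. Let $W_A\subseteq W$ be the subgroup acting trivially on $A$, and let $\Phi_A$ be the set of roots that are trivial on $A$. Over any field, $Z_G(A)^0$ is reductive with root system $\Phi_A$ (see \cite[A.8.12]{CGP}), and $Z_G(A)$ has component group $W_A/W(\Phi_A)$.

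Since $p$ is a torsion prime, the complex group with the same root datum has an elementary abelian $p$-subgroup that lies in no torus \cite[Theorem 2.28]{St}. Take a minimal one. Up to conjugacy it has the form $A(\mathbb{C})\times\langle y\rangle$, with $A$ as above. The element $y$ is not in $Z_G(A)^0$. Otherwise it would lie in a maximal torus of this group, and every such torus contains the central subgroup $A$. Thus $p$ divides the order of $W_A/W(\Phi_A)$. Choose an element $w\in W_A\setminus W(\Phi_A)$ whose order is a power of $p$.

By Lemma~\ref{character} there is a homomorphism $\theta:\Gal(K^s/K)\to\langle w\rangle$ that is surjective on $\Gal(K^s/K^{\sh})$. A theorem of Gille \cite{Gi2} and Raghunathan \cite{Ra} states that every class in $H^1(K,W)$ is the type of a maximal torus of the split semisimple group. Applying it to the derived group, we find $g\in G(K^s)$ such that $g^{-1}\tau(g)$ normalises $T$ and represents $\theta(\tau)$ for all $\tau\in\Gal(K^s/K)$. So $T'=gTg^{-1}$ is a $K$-torus, and the Galois group acts on its characters through $\theta$. As $w$ acts trivially on $A$, the homomorphism
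\[\rho=\Int(g)|_A:A\to T'\subseteq G\]
is defined over $K$.

Suppose that $\rho$ extends to $A_{\OO}\to\GG_x$, and extend scalars to $K^{\sh}$. By Lemma~\ref{toral}, $\rho(A)$ lies in a split torus, hence in a split maximal torus of $G$. So the reductive group $C=Z_G(\rho(A))^0$ is split. In a split reductive group, the Galois group acts on the characters of any maximal torus through the Weyl group. Applied to $T'\subseteq C$, this gives $\theta(\Gal(K^s/K^{\sh}))\subseteq W(\Phi_A)$. This contradicts the choice of $w$. \qed

\begin{remark}
Tameness cannot simply be dropped from the first part of Theorem~\ref{main}. Let $L/K$ be cyclic of degree $p$ and not contained in $K^{\sh}$, and let $G=(\Res_{L/K}\mathbb{G}_m)/\mathbb{G}_m$. This torus has no torsion primes. Its character group is the augmentation ideal $J$ of $\ZZ[\Gal(L/K)]$, and $J/J^2\cong\ZZ/p$ gives an embedding $\mu_p\to G$. As $G$ is anisotropic over $K^{\sh}$, Lemma~\ref{toral} shows that this embedding extends to no smooth model.
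\end{remark}

\section{Applications}\label{applications}

\subsection{Models: proof of Corollary~\ref{cor_models}}

Apply Theorem~\ref{main} to a model $\GG$ and to the identity of $G$. It gives a morphism of models $\GG\to\GG_x$. Any morphism of models is a finite composite of dilatations \cite[Theorem 1.4]{WW}, which proves the first assertion.

Let $G$ be split, semisimple and simply connected. Then $\GG_x$ is the parahoric group scheme of the facet of $x$. There is a morphism of models $\GG_x\to\GG_y$ exactly when $y$ lies in the closure of this facet. So a maximal model is attached to a vertex. Conversely, let $x$ be a vertex and let $\GG_x\to\GG$ be a morphism of models. There is a further morphism $\GG\to\GG_y$, and necessarily $y=x$. The inclusions $\OO[\GG_x]\subseteq\OO[\GG]\subseteq\OO[\GG_x]$ show that $\GG_x$ is maximal.

Finally, let $p$ be a torsion prime and let $\rho$ be the homomorphism constructed in Section~\ref{section_torsion}. It extends to some model $\GG^{\Lambda}$ by Lemma~\ref{stable}. If $\GG^{\Lambda}$ mapped to a smooth model, it would map to some $\GG_x$ by Section~\ref{smooth}, and $\rho$ would extend to $\GG_x$. \qed

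\subsection{Orders: proof of Corollary~\ref{cor_orders}}

As $G$ is adjoint, its adjoint representation is a closed immersion. Let $\Lambda\subset\mathfrak{g}$ be an order and let $y\in\Lambda$. The point $1+\epsilon y$ of $G(K[\epsilon])$, where $\epsilon^2=0$, preserves $\Lambda\otimes\OO[\epsilon]$ because $[y,\Lambda]\subseteq\Lambda$. By \eqref{closure} it lies in $\GG^{\Lambda}(\OO[\epsilon])$. Theorem~\ref{main} gives a morphism of models $\GG^{\Lambda}\to\GG_x$, so $y\in\Lie(\GG_x)$. Thus $\Lambda\subseteq\Lie(\GG_x)$.

If $G$ is split and $a\in\Ap$, then
\[\Lie(\GG_a)=\Lie(T)\oplus\bigoplus_{\alpha\in\Phi}\varpi^{\lceil-\alpha(a)\rceil}\OO X_\alpha\]
for Chevalley root vectors $X_\alpha$. So $\Lie(\GG_a)\subseteq\Lie(\GG_b)$ exactly when $b$ lies in the closure of the facet of $a$. The description of the maximal orders follows. \qed

\begin{example}
The hypothesis on $p$ is needed. Suppose that $K$ contains a primitive $p$-th root of unity $\zeta$, and put $\pi=\zeta-1$. Choose $X,Y\in\GL_p(K)$ with $X^p=Y^p=1$ and $XY=\zeta YX$. The images of the elements $X^iY^j/\pi$ span an order of $\Lie(\PGL_p)$. A vertex of the building has Lie algebra $\mathrm{End}(\Lambda)/\OO$ for a lattice $\Lambda\subset K^p$. If the order were contained in it, the matrix $[X/\pi,Y/\pi]=YX/\pi$ would preserve $\Lambda$. This is impossible, as its determinant is not integral.
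\end{example}

\subsection{Morozov's Theorem and loop groups: proof of Corollary~\ref{cor_field}}

Put $\OO=k[[t]]$ and $K=k((t))$. Choose the embedding $G\subseteq\GL_n$ of Section~\ref{building} over $k$.

\begin{proof}[Proof of the first part]
Put $N=N_G(\mathfrak{u})$ and $D^i=\mathfrak{u}^i\cdot k^n$ for $i\geq0$. These subspaces are stable under the group scheme $N$, and they vanish for large $i$ by Engel's theorem. The lattice
\[\Lambda=\sum_{i\geq0}t^{-i}D^i\otimes_k\OO\]
is stable under $N_{\OO}$ and under $t^{-1}\mathfrak{u}$. By \eqref{closure}, the model $\GG^{\Lambda}$ receives $N_{\OO}$ and contains the $\OO[\epsilon]$-points $1+\epsilon t^{-1}y$ for $y\in\mathfrak{u}$. Theorem~\ref{main} gives a morphism of models $\GG^{\Lambda}\to\GG_x$. Hence the lattices $V_{x,r}$ are stable under $N_{\OO}$, and
\[\mathfrak{u}\cdot V_{x,r}\subseteq tV_{x,r}=V_{x,r+1}.\]
Let $F^r$ be the image of $V_{x,r}\cap\OO^n$ in $k^n$. Then $N$ stabilises $F^r$, and $\mathfrak{u}F^r\subseteq F^{r+1}$.

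By \eqref{bruhat} we can write $x=ba$ with $b\in G(\OO)$ and $a\in\Ap$. If $\bar b\in G(k)$ is the reduction of $b$, then $F^r$ is spanned by the $\bar be_i$ with $\chi_i(a)\geq r$. Choose $\lambda\in X_*(T)$ such that $\langle\chi_i-\chi_j,\lambda\rangle$ has the same sign (positive, negative or zero) as $\chi_i(a)-\chi_j(a)$ for all $i,j$. By \cite[2.1.8]{CGP}, the scheme-theoretic stabiliser of $(F^r)$ in $G$ is the parabolic subgroup $P=\bar bP_G(\lambda)\bar b^{-1}$. Moreover $\mathfrak{n}=\Lie(\Rad_U(P))$ consists of the elements of $\mathfrak{g}$ that strictly raise the filtration. So $N\subseteq P$ and $\mathfrak{u}\subseteq\mathfrak{n}$.

Suppose now that $\mathfrak{u}=\rad_p(N_{\mathfrak{g}}(\mathfrak{u}))$. Since $N_{\mathfrak{g}}(\mathfrak{u})=\Lie(N)\subseteq\Lie(P)$, the intersection $\mathfrak{n}\cap N_{\mathfrak{g}}(\mathfrak{u})$ is a $p$-nil ideal of $N_{\mathfrak{g}}(\mathfrak{u})$. It therefore equals $\mathfrak{u}$. A proper subalgebra of a nilpotent Lie algebra is never its own normaliser, so $\mathfrak{u}=\mathfrak{n}$. Then $P$ normalises $\mathfrak{u}$, and $N=P$.
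\end{proof}

\begin{proof}[Proof of the second part]
Let $R$ be the Hopf algebra of the given group scheme. The homomorphism corresponds to a matrix $h\in G(R((t)))$ with $\Delta(h)=(h\otimes1)(1\otimes h)$. Put
\[\Lambda=\{y\in\OO^n\mid hy\in R[[t]]^n\}.\]
This is a lattice, since the entries of $h$ have poles of bounded order.

Let $y\in\Lambda$ and let $\ell:R\to k$ be a linear form, which we apply to series coefficient by coefficient. Then $\ell(hy)\in\OO^n$, and
\[h\cdot\ell(hy)=(\mathrm{id}\otimes\ell)(\Delta(hy))\in R[[t]]^n.\]
So $\ell(hy)\in\Lambda$ for every $\ell$. This means that the matrix of $h$ in a basis of $\Lambda$ has entries in $R[[t]]$. Applying the antipode gives the same for $h^{-1}$. As $R[[t]]$ is flat over $\OO$, \eqref{closure} shows that $h\in\GG^{\Lambda}(R[[t]])$. Theorem~\ref{main} now gives $h\in\GG_x(R[[t]])$ for some $x$.
\end{proof}

\begin{proof}[Proof of the third part]
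The scheme $\Hom(F,G)$ is affine and of finite type. Let $X$ be its reduced subscheme. Suppose that some $\psi\in k[X]^G$ takes infinitely many values. Then $\psi$ is non-constant on some irreducible curve in $X$, so it has a pole on the smooth completion of this curve. This gives $\rho\in X(K)$ with $\psi(\rho)\notin\OO$. By Corollary~\ref{good_reduction} applied to $F_{\OO}$, a conjugate of $\rho$ lies in $X(\OO_L)$ for some finite extension $L/K$. Hence $\psi(\rho)\in\OO_L\cap K=\OO$, a contradiction.

The algebra $k[X]^G$ is finitely generated and separates closed orbits, so there are only finitely many closed orbits. Finally, let $\rho:F\to G$ factor through no proper parabolic subgroup. Its limit under a cocharacter $\lambda$ exists only if $\rho$ factors through $P_G(\lambda)$, which forces $\lambda$ to be central. By the Hilbert--Mumford criterion, the orbit of $\rho$ is closed.
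\end{proof}

\end{document}
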